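# Very ampleness of logarithmic multiples of adjoint bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be an ample line bundle on a smooth complex projective variety $X$ of dimension $n$. We prove that $j(K_X+40nL)$ is very ample for every integer $j\ge 2\log(n+1)+2$. Thus Fujita's very ampleness conjecture holds up to a factor of order $\log n$. If the fibers of the Albanese map have dimension at most $d$, then $j\ge 2\log(d+1)+4$ suffices. Similar bounds hold for the generation of jets and of multiplier ideals.

## Introduction

Passing from a linear series that defines a finite map to one that defines an embedding usually costs a factor equal to the dimension. The birational version of this loss appears in the work of Chen and Hacon [CH]. For a variety of general type and maximal Albanese dimension, they prove that $|5K_X|$ is generically finite and deduce that $|(5n+1)K_X|$ is birational. For such varieties the factor $n$ was later removed by twisting with $\operatorname{Pic}^0(X)$, and $|3K_X|$ is birational [JLT]. On an arbitrary variety the expected statement is the following.

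**Conjecture (Fujita [F]).** *If $L$ is ample on a smooth projective $n$-fold $X$, then $K_X+(n+1)L$ is globally generated and $K_X+(n+2)L$ is very ample.*

For global generation, Angehrn and Siu [AS] obtained a quadratic bound and Han [Ha] a linear one. A proof of the sharp bound is given in [O].

Much less is known about very ampleness. Demailly and Siu proved that $2K_X+mL$ is very ample for $m$ at least an exponential function of $n$ ([D], [S]). Also, $K_X+(n+2)A$ is very ample whenever $A$ is ample and globally generated [L, Example 1.8.23]. Together with the freeness theorems, this gives a very ample bundle $j(K_X+mL)$ in which both $j$ and $m$ are linear in $n$. We replace the linear factor $j$ by a logarithmic one. Throughout the paper,
$$N:=K_X+40nL .$$

**Theorem 1.** *Let $P$ be a nef line bundle. Then $jN+P$ is very ample for $j\ge 2\log(n+1)+2$. It generates $l$-jets at every point for $j\ge 2\log(n+1)+l+1$.*

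Taking $L=K_X$ gives

**Corollary 2.** *If $K_X$ is ample, then $|mK_X|$ defines an embedding for $m\ge(40n+1)\lceil 2\log(n+1)+2\rceil$.*

The same argument improves the uniform global generation theorem for multiplier ideals (cf. [L, Proposition 9.4.26]).

**Theorem 3.** *Let $D$ be an effective $\mathbb Q$-divisor and $F$ a Cartier divisor such that $F-D$ is nef. Then $\mathcal J(D)\otimes\mathcal O_X(F+jN)$ is globally generated for $j\ge2\log(n+1)+1$.*

For irregular varieties, only the fibers of the Albanese map contribute to the multiple.

**Theorem 4.** *If every fiber of $X\to\operatorname{Alb}(X)$ has dimension at most $d$, then $jN$ is very ample for $j\ge2\log(d+1)+4$.*

The proof has two parts.

In §2 we show that for *every* $k$-dimensional subvariety $V$, with $k\ge1$, some section of $N$ is nonzero on $V$ and vanishes to order greater than $k/2$ at a prescribed point. The degree and the singularities of $V$ play no role. The idea of producing singular divisors in $|K_X+mL|$ by counting conditions is due to Siu [S]. Our count uses Helmke's induction [He] and Han's multiplicity bound for minimal log canonical centers [Ha].

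In §3 we use these sections to cut down the locus that obstructs the extension of a given jet. The pairs that occur there need not be log canonical, so we replace adjunction by the summation formula and Skoda's theorem. Lowering the dimension of the locus from $k$ to $k-1$ costs about $\frac{2}{k+1}N$, and the sum of these costs gives the logarithm.

These results fall short of Fujita's conjecture: the coefficient of $K_X$ still grows with $n$, and we have not been able to remove the logarithm. The constant $40$ is not optimized, but $\mathbb P^n$ shows that the coefficient of $L$ in $N$ must be at least linear in $n$.

## Conventions and Notations

(0.1) We work over $\mathbb C$. The variety $X$ is smooth, connected and projective of dimension $n\ge1$, and $L$ is an ample line bundle. By the cone theorem $N$ is ample. Logarithms are natural.

(0.2) A *formal ideal* is a finite product $\mathfrak a=\prod\mathfrak a_i^{t_i}$, where the $\mathfrak a_i\subset\mathcal O_X$ are nonzero ideals and $t_i\ge0$. It is *rational* if all $t_i$ are rational. Its multiplier ideal is $\mathcal J(\mathfrak a)$. For a prime divisor $E$ over $X$, the log discrepancy is $a(E;\mathfrak a)=A_X(E)-\sum t_i\operatorname{ord}_E\mathfrak a_i$.

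(0.3) We say that $\mathfrak a$ has *degree $\le D$* if there are Cartier divisors $D_i$ such that each $\mathfrak a_i\otimes\mathcal O_X(D_i)$ is globally generated and $D-\sum t_iD_i$ is nef.

(0.4) $I_Z$ is the ideal of a closed subset $Z$, and $\mathfrak m_y$ is the ideal of a point $y$. We allow $Z=X$, with the convention that $\mathcal J(\mathfrak aI_X^\mu)=0$ for $\mu>0$.

## 1. Preliminaries

### 1.1 Multiplier Ideals

**Theorem 1.1.1.** *Let $\mathfrak a$ be a formal ideal.*

(a) (Nadel vanishing) *If $\mathfrak a$ is rational of degree $\le D$, and $M$ is a Cartier divisor with $M-D$ ample, then $H^i(X,\mathcal O_X(K_X+M)\otimes\mathcal J(\mathfrak a))=0$ for $i>0$.*

(b) (Summation) *For ideals $\mathfrak b,\mathfrak c$ and $t\ge0$,*
$$\mathcal J\big(\mathfrak a(\mathfrak b+\mathfrak c)^t\big)\subset\sum_{0\le\mu\le t}\mathcal J(\mathfrak a\,\mathfrak b^{t-\mu}\mathfrak c^{\mu}).$$

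(c) (Skoda) *If the ideal $\mathfrak q$ is locally generated by $k$ elements and $s\ge1$ is an integer, then $\mathcal J(\mathfrak a\,\mathfrak q^{k+s-1})\subset\mathfrak q^s\mathcal J(\mathfrak a)$.*

*Statements (b) and (c) are local on $X$.*

*Proof.* For (a) and (c) see [L, §9.4 and §9.6.C]. For (b) see [T] and [JM]. $\square$

### 1.2 Minimal Log Canonical Centers

Let $\mathfrak a$ be a rational formal ideal which is log canonical (lc) at a point $y$. Among the lc centers through $y$ there is a smallest one [K]. We take it to be $X$ if $\mathfrak a$ is klt at $y$. Set
$$b_y(\mathfrak a)=\max\{\beta\ge0\mid \mathfrak a\,\mathfrak m_y^\beta\text{ is lc at }y\}.$$
Then $b_y(\mathfrak a)=0$ if and only if $\{y\}$ is an lc center.

**Theorem 1.2.1 ([Ha, Theorem 1.4]).** *Assume that $\mathfrak a$ is lc but not klt at $y$, and that its minimal lc center $W$ at $y$ has dimension $w\ge1$. Then $b_y(\mathfrak a)\le w$ and*
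$$\operatorname{mult}_yW\le\frac{(\alpha+c)^{\alpha+c}}{\alpha^\alpha c^c},\qquad\text{where }\ \alpha=\frac{w-b_y(\mathfrak a)}2,\quad c=\operatorname{edim}\mathcal O_{W,y}-w .$$
*The bound is read as $1$ if $\alpha c=0$.*

Han states this for $\mathbb Q$-divisors. It applies here because replacing each ideal by the average of many general members changes neither the lc centers nor $b_y$.

Since $\alpha+c\le n$, the bound is at most $(en/\alpha)^\alpha$. This expression increases with $\alpha$ for $\alpha\le n$, and $\alpha\le w/2$. Therefore
$$b_y(\mathfrak a)\le w,\qquad \operatorname{mult}_yW\le(2en/w)^{w/2}.\tag{1}$$
Both inequalities also hold when $W=X$.

## 2. Adjoint sections on arbitrary subvarieties

The first lemma is a form of Helmke's estimate [He].

**Lemma 2.1.** *Let $\mathfrak a$ be lc at $y$, with minimal lc center $W$ at $y$. Let $\mathfrak b\subset\mathfrak m_y^p+I_W$ be a nonzero ideal and $z\ge0$. If $\mathfrak a\mathfrak b^{z/p}$ is lc at $y$, then*
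$$b_y(\mathfrak a\mathfrak b^{z/p})\le b_y(\mathfrak a)-z.$$

*Proof.* This is clear if $W=X$. Otherwise choose $E$ with center $W$ and $a(E;\mathfrak a)=0$, and put $\beta=b_y(\mathfrak a\mathfrak b^{z/p})$.

For $0<\delta<1$, the formal ideal $(\mathfrak a\mathfrak b^{z/p}\mathfrak m_y^\beta)^{1-\delta}$ is klt at $y$. By Theorem 1.1.1.b there is a $\mu\ge0$ such that
$$\mathfrak a^{1-\delta}\,I_W^\mu\,\mathfrak m_y^{(1-\delta)(z+\beta)-p\mu}$$
is klt at $y$. Evaluating at $E$ gives $\mu<\delta A_X(E)$. Letting $\delta\to0$, we find that $\mathfrak a\,\mathfrak m_y^{z+\beta}$ is lc at $y$. $\square$

The next lemma makes a formal ideal singular at many points of a subvariety $V$, while controlling it only at the generic point of $V$. Every center that has to be cut then contains $V$, and so has dimension at least $\dim V$.

**Lemma 2.2.** *Let $V\subset X$ be irreducible of dimension $k\ge0$, and let $\Sigma\subset V$ be a set of at most $r$ points, where $r\ge1$. Let $\mathfrak a$ be rational and lc at the generic point $\eta$ of $V$. Put*
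$$\Theta(w)=r^{1/w}\sqrt{6n/w},\qquad C(k,r)=\sum_{i=1}^n\Theta(\max\{i,k\}).$$
*Then there is a rational formal ideal $\mathfrak c$ of degree $\le C(k,r)L$ such that:*

(a) *$\mathfrak a\mathfrak c$ is lc at $\eta$;*

(b) *for each $y\in\Sigma$ there is a divisor $E$ with $a(E;\mathfrak a\mathfrak c)\le0$, whose center contains $y$ and either equals $\{y\}$ or does not contain $V$.*

*Proof.* Since $2e<6$, we can choose rational numbers $\theta(w)$ with
$$r^{1/w}\sqrt{2en/w}<\theta(w)\le\Theta(w).$$
We multiply $\mathfrak a$ by one factor at a time, keeping it lc at $\eta$. Call $y\in\Sigma$ *settled* if a divisor as in (b) exists for the current formal ideal. A settled point remains settled.

Suppose that some point is unsettled. Let $W$ be the minimal lc center at a general point of $V$. This is the smallest lc center containing $V$, or $X$ if there is none. Put $w=\dim W$.

If $y$ is unsettled, then $\mathfrak a$ is lc at $y$ and every lc center through $y$ contains $V$. Hence $W$ is also the minimal lc center at $y$, and $w\ge\max\{1,k\}$. So (1) applies at every unsettled point.

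We keep track of a rational number $b$, initially $n$, such that $b_y(\mathfrak a)\le b$ for all unsettled $y$. By (1) we may replace $b$ with $\min\{b,w\}$.

By (1) and the choice of $\theta(w)$,
$$\sum_{y\text{ unsettled}}\operatorname{mult}_yW<\theta(w)^w\,(L^w\cdot W).$$
Take $q$ large and divisible, and put $p=q/\theta(w)$. Comparing the Hilbert polynomial of $W$ with its Hilbert–Samuel polynomials, we find a nonzero $u\in H^0(W,qL)$ which lies in $\mathfrak m_y^p\mathcal O_W$ for all unsettled $y$.

Let $\mathfrak b\subset\mathcal O_X$ be the ideal of the subscheme $\{u=0\}\subset W$. Then $\mathfrak b\subset\mathfrak m_y^p+I_W$ for these $y$. For $q\gg0$, the section $u$ lifts to $X$ and $I_W(qL)$ is globally generated. Thus $\mathfrak b^{z/p}$ has degree $\le z\,\theta(w)L$.

Let $z$ be the largest number in $[0,b]$ for which $\mathfrak a\mathfrak b^{z/p}$ is lc at $\eta$. It is rational. Replace $\mathfrak a$ with $\mathfrak a\mathfrak b^{z/p}$. By Lemma 2.1 we may replace $b$ with $b-z$. There are two cases.

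* If $z=b$, an unsettled point would have $b_y=0$ and so would be an lc center. Hence all points are settled.
* If $z<b$, there is now an lc center containing $V$ and contained in $\{u=0\}$. So $\dim W$ has dropped.

The procedure therefore ends with all points settled.

The intervals $(b-z,b]$ of the successive steps are disjoint subsets of $(0,n]$. If $\zeta$ lies in the interval of a step, then $w\ge\max\{\lceil\zeta\rceil,k\}$ for that step. Since $\Theta$ is decreasing,
$$\sum z\,\theta(w)\le\int_0^n\Theta(\max\{\lceil\zeta\rceil,k\})\,d\zeta=C(k,r).\qquad\square$$

For $1\le k\le n$ set
$$h_k=\lfloor k/2\rfloor,\qquad r_k=2\binom{n+h_k}{h_k}.$$

**Lemma 2.3.** *$C(k,r_k)+C(0,1)<40n$.*

*Proof.* First, $C(0,1)=\sum_{i\le n}\sqrt{6n/i}\le2\sqrt6\,n$.

Put $R=r_k^{1/k}$. We claim that $R^2\le 6en/k$. For $k=1$ this holds because $R=2$. For $k\ge2$ it follows from
$$\binom{n+h_k}{h_k}\le\Big(\frac{3en}{2h_k}\Big)^{h_k}\le\Big(\frac{3en}k\Big)^{k/2}.$$
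In particular $R\sqrt{6nk}\le6\sqrt e\,n<10n$.

For $i>k$, convexity gives $r_k^{1/i}=R^{k/i}\le1+kR/i$. Since $\sum_{i>k}i^{-3/2}\le2/\sqrt k$, we obtain
$$C(k,r_k)\le R\sqrt{6nk}+\sum_{k<i\le n}\Big(1+\frac{kR}i\Big)\sqrt{\frac{6n}i}\le3R\sqrt{6nk}+2\sqrt6\,n .$$
The total is at most $(30+4\sqrt6)n<40n$. $\square$

**Theorem 2.4.** *Let $V\subset X$ be any irreducible subvariety of dimension $k\ge1$. Then the restriction map $H^0(X,N)\to H^0(V,N)$ has rank greater than $r_k$.*

*Proof.* Otherwise there is a set $\Sigma\subset V$ of at most $r_k$ points such that every section of $N$ vanishing on $\Sigma$ vanishes on $V$.

Apply Lemma 2.2 to $V$, $\Sigma$ and the unit ideal. We obtain $\mathfrak a_1$, lc at the generic point of $V$, and for each $y\in\Sigma$ a divisor $E_y$ with $a(E_y;\mathfrak a_1)\le0$. Let $Y$ be the union of the centers of the $E_y$. It contains $\Sigma$, and it does not contain $V$ because $k\ge1$. Choose $y_0\in V\setminus Y$ at which $\mathfrak a_1$ is lc.

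Apply Lemma 2.2 again, starting from $\mathfrak a_1$, with $\{y_0\}$ in place of both $V$ and $\Sigma$. We obtain $\mathfrak a_2=\mathfrak a_1\mathfrak c$, which is lc at $y_0$ and has $\{y_0\}$ as an lc center. For rational numbers $0<\delta\ll\varepsilon\ll1$ put
$$\mathfrak a_3=\mathfrak a_2^{1-\delta}\,(I_Y\mathfrak m_{y_0})^\varepsilon .$$
Then $\mathfrak a_3$ is klt in a punctured neighborhood of $y_0$, and it is not klt at $y_0$ or at any point of $\Sigma$. By Lemma 2.3 it has degree $\le tL$ for some $t<40n$.

By Nadel vanishing, $H^0(X,N)$ surjects onto $H^0(X,N\otimes\mathcal O_X/\mathcal J(\mathfrak a_3))$. Since $y_0$ is an isolated point of the zero scheme of $\mathcal J(\mathfrak a_3)$, some section of $N$ vanishes on $\Sigma$ but not at $y_0$. This is a contradiction. $\square$

**Corollary 2.5.** *Let $S\subset X$ consist of one or two points, and let $Z\subset X$ be closed of dimension $k\ge1$. Then there is a section $\sigma\in H^0(X,N\otimes I_S^{h_k+1})$ with $\dim(Z\cap\{\sigma=0\})<k$.*

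*Proof.* The subspace $H^0(X,N\otimes I_S^{h_k+1})$ has codimension at most $r_k$ in $H^0(X,N)$. By Theorem 2.4, its general member vanishes identically on no $k$-dimensional component of $Z$. $\square$

## 3. Very ampleness of multiples of adjoint bundles

All the theorems of the introduction will be deduced from the following statement. The ideal $\mathfrak b_0$ is needed only for Theorem 4. Elsewhere we take $\mathfrak b_0=0$, $\gamma_0=0$ and $d=n$.

**Theorem 3.1.** *Let $S\subset X$ consist of one or two points, let $\mathfrak m=I_S$, and let $s\ge1$ be an integer. Let $\mathfrak a_0$ be a rational formal ideal of degree $\le B$, and put $J_0=\mathcal J(\mathfrak a_0)$. Let $\mathfrak b_0\subset\mathfrak m$ be an ideal which is zero or has degree $\le\gamma_0N$, with $\gamma_0\ge0$, and whose zero set has dimension at most $d$. Put*
$$T=(n+s-1)\gamma_0+s-1+2\log(d+1).$$
*If $M$ is a Cartier divisor such that $M-B-TN$ is ample, then*
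$$H^0\big(X,\mathcal O_X(K_X+M)\otimes J_0\big)\longrightarrow H^0\big(X,\mathcal O_X(K_X+M)\otimes J_0/\mathfrak m^sJ_0\big)$$
*is surjective.*

*Proof.* Suppose not, and choose a nonzero linear form $\lambda$ on the target which vanishes on the image.

Call an ideal $J\subset J_0$ *null* if $\lambda$ vanishes on the stalks of $\mathcal O_X(K_X+M)\otimes J$ along $S$. This condition depends only on a neighborhood of $S$, and it is preserved by sums and by passing to subideals. The ideal $\mathfrak m^sJ_0$ is null, and $J_0$ is not. A formal ideal $\mathfrak a=\mathfrak a_0\mathfrak c$ is called null if $\mathcal J(\mathfrak a)$ is null.

Let $Z\subset X$ be closed and let $t,g\ge0$ be real numbers. We call $(Z,t,g)$ *admissible* if for every $\varepsilon>0$ there is a rational formal ideal $\mathfrak c_\varepsilon$ of degree $\le(t+\varepsilon)N$ such that $\mathfrak a_\varepsilon=\mathfrak a_0\mathfrak c_\varepsilon$ satisfies:

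i) $\mathfrak a_\varepsilon$ is not null;

ii) $\mathfrak a_\varepsilon I_Z^\varepsilon$ is null;

iii) $\mathfrak a_\varepsilon\mathfrak m^{g+\varepsilon}$ is null.

By Theorem 1.1.1.c and (0.4), the triple $(X,0,n+s-1)$ is admissible, with $\mathfrak c_\varepsilon$ trivial.

**Step 1.** *If $(Z,t,g)$ is admissible and $\dim Z=k\ge1$, then $(Z,t,k+s-1)$ is admissible.*

On a small affine neighborhood of $S$, choose an ideal $\mathfrak q\subset\mathfrak m$ generated by $k$ general elements. It is a reduction of $\mathfrak m$ on $Z$. So there is a $p_0$ such that
$$\mathfrak m^p\subset\mathfrak q^{p-p_0}+I_Z\qquad\text{for all }p>p_0 .$$
Fix $g'>k+s-1$. Choose $p$ with $(1-p_0/p)g'>k+s-1$, and let $\varepsilon$ be so small that
$$(1-p_0/p)g'-p\varepsilon\ge k+s-1.$$
By Theorem 1.1.1.b,
$$\mathcal J(\mathfrak a_\varepsilon\mathfrak m^{g'})\subset\sum_{0\le\mu\le g'/p}\mathcal J\big(\mathfrak a_\varepsilon\,I_Z^\mu\,\mathfrak q^{(p-p_0)(g'/p-\mu)}\big).$$
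The terms with $\mu\ge\varepsilon$ are null by ii). In the other terms the exponent of $\mathfrak q$ is at least $k+s-1$, so by Theorem 1.1.1.c they lie in $\mathfrak q^s\mathcal J(\mathfrak a_\varepsilon)\subset\mathfrak m^sJ_0$.

Hence $\mathfrak a_\varepsilon\mathfrak m^{g'}$ is null for all small $\varepsilon$. Since $g'>k+s-1$ was arbitrary, the assertion follows.

**Step 2.** *Let $(Z,t,g)$ be admissible. Let $\mathfrak b\subset\mathfrak m^p+I_Z$ be a nonzero ideal of degree $\le p\gamma N$, with zero set $Z'$. Then $(Z',\,t+\gamma z,\,g-z)$ is admissible for some $z\in[0,g]$.*

For $z,z'\ge0$, Theorem 1.1.1.b gives
$$\mathcal J(\mathfrak a_\varepsilon\mathfrak b^{z/p}\mathfrak m^{z'})\subset\sum_{0\le\mu\le z/p}\mathcal J\big(\mathfrak a_\varepsilon\,I_Z^\mu\,\mathfrak m^{z+z'-p\mu}\big).$$
Using ii) for $\mu\ge\varepsilon$ and iii) for $\mu<\varepsilon$, we see that
$$\mathfrak a_\varepsilon\mathfrak b^{z/p}\mathfrak m^{z'}\ \text{ is null whenever }\ z+z'\ge g+(p+1)\varepsilon.\tag{2}$$
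By i) and (2), there is a rational number $z_\varepsilon$ with $0\le z_\varepsilon<g+(p+1)\varepsilon$ such that
$$\mathfrak a'_\varepsilon:=\mathfrak a_\varepsilon\mathfrak b^{z_\varepsilon/p}\ \text{ is not null},\qquad \mathfrak a'_\varepsilon\mathfrak b^{\varepsilon}\ \text{ is null}.$$
Choose $l$, independent of $\varepsilon$, with $I_{Z'}^l\subset\mathfrak b$. Then:

* $\mathfrak a'_\varepsilon I_{Z'}^{l\varepsilon}$ is null;
* $\mathfrak a'_\varepsilon\mathfrak m^{g-z_\varepsilon+(p+1)\varepsilon}$ is null, by (2);
* $\mathfrak c_\varepsilon\mathfrak b^{z_\varepsilon/p}$ has degree $\le(t+\varepsilon+\gamma z_\varepsilon)N$.

Any limit point $z$ of the $z_\varepsilon$ as $\varepsilon\to0$ therefore has the required property.

**Step 3.** *There is an admissible triple $(Z,t,g)$ with $Z$ finite and $t\le T$.*

Start from $(X,0,n+s-1)$. If $\mathfrak b_0\neq0$, apply Step 2 with $\mathfrak b=\mathfrak b_0$ and $p=1$. In either case we reach an admissible triple with $\dim Z\le d$ and $t\le(n+s-1)\gamma_0$. If $d=0$ we are done.

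Suppose that $(Z,t,g)$ is admissible and $\dim Z=k\ge1$. By Step 1 we may replace $g$ with $\min\{g,k+s-1\}$. Take $\sigma$ as in Corollary 2.5, take $q$ such that $I_Z(qN)$ is globally generated, and put
$$\mathfrak b=(\sigma^q)+I_Z .$$
This ideal has degree $\le qN$, it lies in $\mathfrak m^{q(h_k+1)}+I_Z$, and its zero set $Z'$ has dimension less than $k$. Step 2 gives an admissible triple $(Z',t+\gamma z,g-z)$, where
$$\gamma=\frac1{h_k+1}\le\frac2{k+1}.$$
Repeat this until $Z$ is finite.

The intervals $(g-z,g]$ of these steps are disjoint subsets of $(0,d+s-1]$. If $\zeta$ lies in the interval of a step, then $k\ge\max\{1,\zeta-s+1\}$ for that step. The total increase of $t$ is therefore at most
$$\int_0^{d+s-1}\min\Big\{1,\ \frac{2}{\max\{2,\zeta-s+2\}}\Big\}\,d\zeta=s+2\log\frac{d+1}2\le s-1+2\log(d+1).$$
Hence $t\le T$.

**Step 4.** *Conclusion.*

Take the triple of Step 3 and a small rational $\varepsilon>0$. Put $J'=\mathcal J(\mathfrak a_\varepsilon)$ and $J=\mathcal J(\mathfrak a_\varepsilon I_Z^\varepsilon)$.

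The quotient $J'/J$ is supported on the finite set $Z$. By i) and ii), $\lambda$ induces a nonzero linear form on $H^0(X,\mathcal O_X(K_X+M)\otimes J'/J)$.

The formal ideal $\mathfrak a_\varepsilon I_Z^\varepsilon$ has degree $\le B+(T+c\varepsilon)N$, with $c$ independent of $\varepsilon$. For small $\varepsilon$, Nadel vanishing gives $H^1(X,\mathcal O_X(K_X+M)\otimes J)=0$. So $\lambda$ is nonzero on some global section of $\mathcal O_X(K_X+M)\otimes J'$. Since $J'\subset J_0$, this contradicts the choice of $\lambda$. $\square$

*Proof of Theorems 1 and 3.* We use Theorem 3.1 with $\mathfrak b_0=0$, so that $T=s-1+2\log(n+1)$. Note that
$$jN-K_X-TN=(j-1-T)N+40nL$$
is ample whenever $j\ge s+2\log(n+1)$.

For Theorem 1, take $\mathfrak a_0$ trivial and $M=jN+P-K_X$. The case $s=2$ separates points and tangent vectors, and the case $s=l+1$ gives $l$-jets.

For Theorem 3, let $\mathfrak a_0$ be the formal ideal defined by $D$, and take $B=D$, $M=F+jN-K_X$ and $s=1$. Nakayama's lemma completes the proof. $\square$

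To prove Theorem 4 we pass to an étale cover and then descend. The descent is a finite version of the three-factor argument used for Lefschetz's theorem and by Pareschi and Popa [PP].

Let $A=\operatorname{Alb}(X)$, and let $\pi:X_p\to X$ be the connected étale cover induced by multiplication by an integer $p$ on $A$. Then $\pi_*\mathcal O_{X_p}=\bigoplus_{P\in G}P$, where $G$ is the group of $p$-torsion points of $\operatorname{Pic}^0(X)$.

**Lemma 3.2.** *Let $F$ and $F'$ be line bundles such that $F\otimes P$ and $F'\otimes P$ are globally generated for all $P\in G$. If $\pi^*F$ is very ample, then so is $F\otimes F'^{\otimes2}$.*

*Proof.* Suppose that the sections of $F\otimes F'^{\otimes2}$ have one-dimensional restriction to a subscheme $\xi$ of length two. Choose $\xi'\subset X_p$ mapping isomorphically onto $\xi$.

View $H^0(X,F\otimes P)$ as an eigenspace in $H^0(X_p,\pi^*F)$, and let $U(P)$ be its restriction to $\xi'$. Define $U'(P)$ in the same way from $F'$. Each of these spaces contains a nowhere vanishing section. All the products $U(P)\,U'(Q)\,U'(P^{-1}Q^{-1})$ lie in one fixed line. Hence every $U(P)$ and every $U'(P)$ is a line.

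Trivialize $\pi^*F$ and $\pi^*F'$ on $\xi'$ so that $U(\mathcal O_X)$ and $U'(\mathcal O_X)$ are spanned by $1$. The lines then define elements $u(P),u'(P)$ of the group $\mathcal G=H^0(\mathcal O_{\xi'})^*/\mathbb C^*$, and
$$u(P)\,u'(Q)\,u'(P^{-1}Q^{-1})=1 .$$
It follows that $u=u'$ and that $u:G\to\mathcal G$ is a homomorphism.

If $\xi$ is not reduced, then $\mathcal G\cong\mathbb C$ is torsion free, so $u$ is trivial. If $\xi$ is reduced, then $\mathcal G\cong\mathbb C^*$. In this case, changing the lift of one of the two points multiplies $u$ by an arbitrary character of $G$, so we may again assume that $u$ is trivial.

In both cases $H^0(X_p,\pi^*F)=\bigoplus_PH^0(X,F\otimes P)$ has one-dimensional restriction to $\xi'$. This contradicts the very ampleness of $\pi^*F$. $\square$

*Proof of Theorem 4.* Let $a:X\to A$ be the Albanese map and $H$ a very ample divisor on $A$. Choose $c>0$ such that $cN-2a^*H$ is nef. Choose $p$ so large that
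$$40nL-(n+1)cp^{-2}N$$
is ample.

The induced map $a_p:X_p\to A$ has fibers of dimension at most $d$, and $p^2a_p^*H\equiv\pi^*a^*H$. Moreover $\pi^*N=K_{X_p}+40n\pi^*L$, so Theorem 3.1 applies on $X_p$.

Let $S\subset X_p$ consist of one or two points, and put $\mathfrak b_0=I_{a_p(S)}\cdot\mathcal O_{X_p}$. Its zero set has dimension at most $d$. Since $I_{a_p(S)}(2H)$ is globally generated, we may take $\gamma_0=cp^{-2}$. Theorem 3.1, with $s=2$ and $\mathfrak a_0$ trivial, now shows that $\pi^*(iN)$ is very ample for every integer $i\ge2\log(d+1)+2$.

For $P\in G$ we can write $N+P=K_X+40nL'$ with $L'$ ample, because $\operatorname{Pic}^0(X)$ is divisible. By [Ha, Theorem 1.1], $K_X+mL'$ is globally generated for all $m\ge2n$. So $N+P$, and hence $iN+P$, is globally generated. Lemma 3.2, with $F=iN$ and $F'=N$, shows that $(i+2)N$ is very ample. $\square$
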